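\documentclass[10pt,a4paper]{article}

\usepackage{fullpage,enumerate}
\usepackage{amssymb,amsmath}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}

\newenvironment{proof*}{\smallskip\par\noindent\emph{Proof. }
 \ignorespaces}{\hfill$\Box$\smallskip\par\ignorespaces}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{\textbf{Stress tensor bounds and the extension of two-dimensional quantum field theories to curved spacetimes}}
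\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Abstract}

A quantum field theory is usually given in Minkowski space only, and it is not clear that it can be coupled to a curved metric. We prove that in $1+1$ dimensions a stress tensor of canonical dimension is enough. We start from any additive Haag-Kastler net with a stress tensor whose matrix elements between states of energy at most $E$ are $O(E^2)$. From it we construct a locally covariant quantum field theory on all simply connected globally hyperbolic Lorentzian surfaces. This theory is causal, satisfies the time-slice axiom and reduces to the given one in Minkowski space. The construction is non-perturbative and needs no Lagrangian, conformal symmetry or mass gap. In each spacetime the theory has a stress tensor, which is conserved up to the gravitational anomaly and obeys state-independent quantum energy inequalities. Pointwise stress tensor bounds on scalar fields carry over from Minkowski space to all these spacetimes.

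\section{Introduction}\label{sec:intro}

The principle of local covariance \cite{BFV2003} asks that a quantum field theory be defined on all globally hyperbolic spacetimes at once. In contrast, the Wightman and Haag-Kastler axioms describe a theory in Minkowski space alone, and much of their power comes from the Hamiltonian $H$. Bounds in terms of $H$, for example, relate local algebras to pointlike fields \cite{FH1981,Bos2005}.

Sanders \cite{San2024} proposed to let the stress tensor take over the role of $H$ in curved spacetimes. He proved such stress tensor bounds for the massive free scalar field, and he suggested that they could link algebras and fields in any locally covariant theory with a stress tensor. This presupposes that the theory exists in curved spacetimes. The stress tensor describes the first order response to a change of the metric, so it is natural to ask whether it can be used to construct the theory there.

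Outside perturbation theory (see \cite{HW2015}), earlier constructions rely on special structure. Free fields have linear equations of motion, and conformal theories in two dimensions can be transplanted by conformal embeddings, cf.\ \cite{BGS2022}. The $P(\phi)_2$ and sine-Gordon models have been constructed in de Sitter space \cite{FHN1975,JM2017,CFM2024}, and $P(\phi)_2$ dynamics with variable coefficients was studied in \cite{Dim1984,Schl2005}.

In this paper we give a model-independent answer in $1+1$ dimensions. Besides standard axioms we assume only that
\begin{align}
\|Q_ET_{\mu\nu}(0)Q_E\|&\le CE^2\qquad(E\ge1)\,,\label{eq:canonical}
\end{align}
where $Q_E$ is the spectral projection of $H$ for $[0,E]$. Our main result, Theorem \ref{thm:main}, is that every such theory extends to a locally covariant theory on all simply connected globally hyperbolic surfaces, with Einstein causality and the time-slice property. The metric need not be analytic, stationary or close to a flat one.

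We then construct the stress tensor of the extended theory and prove the quantum energy inequality (QEI)
\begin{align}
\omega(T_{\mu\nu}(t^{\mu}t^{\nu}F^2))&\ge-c\notag
\end{align}
for all timelike vector fields $t^{\mu}$ and real test functions $F$, with $c$ independent of the state $\omega$ of locally finite energy. We also show that a bound of the type found in \cite{San2024},
\begin{align}
|\omega(\phi(p))|&\le C(\omega(T_{\mu\nu}(t^{\mu}t^{\nu}F^2))+c)\,,\notag
\end{align}
holds for a scalar field in all these spacetimes as soon as it holds in Minkowski space.

The idea is to attach a copy of the Minkowski time-zero net to each spacelike geodesic. A neighbouring geodesic is described by a Jacobi field with normal component $N$, and we pass to it with the generator $\int N(x)T_{00}(0,x)\dd x$. Two such generators commute into the momentum density, smeared with the Wronskian of the two Jacobi fields. This Wronskian is constant, so the commutator is just a translation along the geodesic. As a result the transport does not depend on the path.

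The commutation relation is due to Dirac and Schwinger \cite{Dir1962,Schw1963}, and its formal connection with path independence is well known \cite{Tei1973}. Cannon and Jaffe \cite{CJ1970} used local generators of this kind to prove Lorentz covariance of the $\phi^4_2$ model. Here we derive the relation from the axioms, integrate it, and show that the resulting evolution respects the curved light cones exactly.

The preparatory estimates in Minkowski space adapt the theorem of L\"uscher and Mack \cite{Mac1988} and the QEIs of Flanagan \cite{Fla1997} and of Fewster and Hollands \cite{FHo2005}. Related results on non-conformal theories in flat space include the averaged null energy condition \cite{Ver2000}, the Virasoro algebra on null planes \cite{CTT2017}, a QEI for the Ising model \cite{BCF2013} and the entropic energy bounds of \cite{FR2025,HLM2026}.

Section \ref{sec:flat} contains our assumptions and the results in Minkowski space. It uses facts about propagators that are collected in Appendix \ref{app:prop}. Section \ref{sec:causal} proves that the evolution is causal and Section \ref{sec:transport} that it is path independent. The main theorem follows in Section \ref{sec:main} and the stress tensor bounds in Section \ref{sec:bounds}. Section \ref{sec:discussion} discusses what remains open.

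\section{On stress tensors of canonical dimension}\label{sec:flat}

Let $M_0=(\R^2,\dd t^2-\dd x^2)$, $u=t+x$ and $v=t-x$. A double cone is a bounded open rectangle in the coordinates $(u,v)$. Our first assumption is standard.
\begin{enumerate}[({A}1)]
\item $O\mapsto\A(O)$ is an isotonous, local net of von Neumann algebras on a Hilbert space $\cH$, indexed by double cones. It is additive: $\A(O)=\bigvee_k\A(O_k)$ when $O=\bigcup_kO_k$. It is covariant under a continuous unitary representation $U$ of the proper orthochronous Poincar\'e group, with $U(a)=e^{ia^{\mu}P_{\mu}}$, $H:=P_0$ and $H\pm P_1\ge0$. The translation invariant vectors are the multiples of a cyclic, $U$-invariant unit vector $\Omega$.
\end{enumerate}
For a bounded open interval $I$ we let $O_I$ be the double cone with base $\{0\}\times I$ and $\A(I):=\A(O_I)$. We write $\cH_s$ for the domain of $(1+H)^s$, $\cH_{-s}$ for its dual and $\cD=\bigcap_s\cH_s$. A bounded operator $A$ is \emph{smooth} if $g\mapsto U(g)AU(g)^*$ is smooth in norm. It is \emph{regular} if $A$ and $A^*$ preserve $\cH_{1/2}$. Smooth operators are regular and preserve $\cD$, and the smooth elements of $\A(O)$ are weakly dense.
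\begin{enumerate}[({A}1)]
\setcounter{enumi}{1}
\item $T_{\mu\nu}(p)=U(p)T_{\mu\nu}(0)U(p)^*$ are continuous Hermitean forms on $\cD$ that satisfy (\ref{eq:canonical}). They constitute a symmetric, conserved and covariant tensor field with vanishing vacuum expectation value.
\end{enumerate}
A dyadic decomposition of the spectrum of $H$ shows that $T_{\mu\nu}(0)$ is bounded on $\cH_3$. Hence $T_{\mu\nu}(f)$ preserves $\cD$ for $f\in C_0^{\infty}(M_0)$. By a \emph{local operator} in $O$ we mean a smooth element of $\A(O)$ or an operator $T_{\mu\nu}(f)$ with $\supp f\subset O$. The last two assumptions say that $T_{\mu\nu}$ belongs to the net and generates its Poincar\'e symmetry. Both are understood in terms of forms on $\cD$.
\begin{enumerate}[({A}1)]
\setcounter{enumi}{2}
\item $T_{\mu\nu}(p)$ commutes with the local operators spacelike to $p$, and with the smooth elements of $\A(O)'$ when $p\in O$.
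\item If $\xi$ is a Killing field with flow $g_s$, $A$ is a local operator in $O_I$ and $\chi\in C_0^{\infty}(\R)$ equals $1$ near $\overline{I}$, then
\begin{align}
\partial_sU(g_s)AU(g_s)^*|_{s=0}&=i\Big[\int\chi(x)(\xi^{\mu}T_{0\mu})(0,x)\dd x,A\Big]\,.\notag
\end{align}
\end{enumerate}

\begin{remark}
The estimate (\ref{eq:canonical}) says that $T_{\mu\nu}$ has dimension two, which is the behaviour expected of a theory with a conformal ultraviolet limit. For a field of dimension two in a dilation covariant theory it follows from any polynomial $H$-bound by scaling. It holds for the free scalar field of mass $m>0$, because the annihilation parts of $m\phi(0)$ and $\partial_{\mu}\phi(0)$ have norm $O(E)$ on $Q_E\cH$. For a free Majorana field and its derivatives the corresponding norms are $O(E^{1/2})$ and $O(E^{3/2})$, which again gives (\ref{eq:canonical}).
\end{remark}

We assume (A1)--(A4) throughout, and we recall some standard consequences of (A1). By the Reeh-Schlieder theorem and smoothing, the vectors $A\Omega$ with smooth $A\in\A(O)$ are dense in each $\cH_s$. The generators $P_u=\frac12(H+P_1)$ and $P_v=\frac12(H-P_1)$ have absolutely continuous spectrum away from $0$. A vector that is invariant under boosts, or under spatial translations, is a multiple of $\Omega$.

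We begin with the stress tensor on null lines. Set $\theta_v(f)=\int f(u)T_{uu}(u,v)\dd u$ and $f_R=f(\cdot/R)$ for $f\in C_0^{\infty}(\R)$, and let $\cD_u$ be the space of smooth vectors for $P_u$. In this section $\chi$ is a test function with $0\le\chi\le1$ and $\chi=1$ near $0$. Conservation implies that the one-form $\mathcal{J}=T_{uu}\dd u-T_{uv}\dd v$ is closed. On the line $t=0$ it equals $\frac12(T_{00}+T_{01})\dd x$.

\begin{lemma}\label{lem:null}
Let $\psi,\psi'\in\cD$ and let $A$ be a local operator.
\begin{enumerate}[(a)]
\item $T_{uu}(0)$ is bounded for the norm $\|(1+P_u)^3\cdot\|$. The operator $\theta_v(f)$ preserves $\cD_u$ and depends strongly continuously on $v$ there, and $\|\theta_v(f_R)\Omega\|=R^{-1}\|\theta_0(f)\Omega\|$. If $v\ge w$ and $\supp f$ lies to the left of $\supp g$, then $[\theta_v(f),\theta_w(g)]=0$.
\item $\langle\psi,T_{uv}(u,v)\psi'\rangle\to0$ as $u\to\pm\infty$.
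\item The improper integral $\int\langle\psi,[T_{uu}(u,v),A]\psi'\rangle\dd u$ converges at both ends and equals $\langle\psi,[P_u,A]\psi'\rangle$. Consequently $\langle\psi,\theta_v(f_R)A\Omega\rangle\to f(0)\langle\psi,P_uA\Omega\rangle$ as $R\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof*}
(a) Conjugation by a boost sends $(P_u,P_v,T_{uu}(0))$ to $(\lambda P_u,\lambda^{-1}P_v,\lambda^2T_{uu}(0))$. Taking $E=\lambda\epsilon$ in (\ref{eq:canonical}) we find that $T_{uu}(0)$ has norm at most $C\epsilon^2$ on the spectral subspace $P_u+\lambda^{-2}P_v\le\epsilon$. Letting $\lambda\to\infty$ and decomposing the spectrum of $P_u$ dyadically gives the bound. The mapping property then follows from $i[P_u,\theta_v(f)]=-\theta_v(f')$. Continuity and scaling follow from covariance. The commutator vanishes for $v>w$ by (A3), and hence for $v=w$.

(b) The forms are uniformly bounded on $\cH_3$. We may therefore take $\psi=B\Omega$ and $\psi'=B'\Omega$, where $B,B'$ are smooth and spacelike to $(u,v)$ for all large $\pm u$. With $\eta=(1+H)^{-4}T_{uv}(0)\Omega$ the matrix element becomes $\langle(1+H)^4B'^*B\Omega,e^{iuP_u+ivP_v}\eta\rangle$. Now $e^{iuP_u}$ converges weakly to the projection $\Pi_0$ onto $\ker P_u$. The identity $\partial_vT_{uv}+\partial_uT_{vv}=0$ gives $P_v\Pi_0\eta=0$. So $\Pi_0\eta$ is a multiple of $\Omega$, and it vanishes by (A2).

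(c) The closed form $\langle\psi,[\mathcal{J},A]\psi'\rangle$ vanishes spacelike to $A$. By (A4) its integral over $t=0$ is $\langle\psi,[P_u,A]\psi'\rangle$. By Stokes' theorem its integral over $[-a,b]\times\{v\}$ differs from this by integrals over fixed bounded $v$-intervals at $u=-a$ and $u=b$. These tend to $0$ as $a,b\to\infty$, by (b) and dominated convergence. For the last claim we integrate by parts and use $\theta_v(f_R)\Omega\to0$.
\end{proof*}

On a null line the boosts act as dilations, so we can follow L\"uscher and Mack.

\begin{lemma}\label{lem:vir}
There is a $c_+\ge0$ such that on $\cD_u$
\begin{align}
i[\theta_v(f),\theta_v(g)]&=\theta_v(f'g-fg')-\frac{c_+}{24\pi}\int f'''g\,.\label{eq:vir}
\end{align}
\end{lemma}
\begin{proof*}
We may take $v=0$ and write $\theta=\theta_0$. The form-valued distribution $f\mapsto i[\theta(f),T_{uu}(0)]$ has finite order and is supported at $0$. It therefore equals $\sum_kf^{(k)}(0)B_k$, with forms $B_k$ that are bounded by powers of $1+P_u$. Translating the $B_k$ along the null line and smearing, we get $i[\theta(f),\theta(g)]=\sum_kB_k(f^{(k)}g)$.

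A boost multiplies $B_k$ by $\lambda^{3-k}$. If $\Pi_{\epsilon}$ is the spectral projection of $P_u$ for $[0,\epsilon]$, this gives $\|\Pi_{\epsilon}B_k\Pi_{\epsilon}\|=\epsilon^{3-k}\|\Pi_1B_k\Pi_1\|$. The left-hand side is non-decreasing in $\epsilon$, so $B_k=0$ for $k>3$, while $B_3$ is bounded and boost invariant. Then $B_3\Omega$ is a multiple of $\Omega$. Since $B_3$ commutes with the smooth operators spacelike to $0$, it is a real number, which we call $-c_+/24\pi$. Antisymmetry of the commutator now reads
\begin{align}
2B_0(fg)+B_1((fg)')+B_2((fg)''-2f'g')&=0\,.\notag
\end{align}
Replacing $(f,g)$ by $(e^{i\lambda u}f,e^{-i\lambda u}g)$ shows that $B_2=0$. We obtain (\ref{eq:vir}) with $\tilde{\theta}=\frac12B_1$ in place of $\theta$ on the right-hand side.

To identify $\tilde{\theta}$, let $A$ be smooth and localized in $\{v>0\}$, and consider
\begin{align}
F_R(w)&=\langle A\Omega,\theta(\chi_R)\theta_w(g)\Omega\rangle\,,\qquad w\le0\,.\notag
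\end{align}
Write $\chi_{2R}-\chi_R=f^+_R+f^-_R$ with $\supp f^{\pm}\subset\{\pm u>0\}$. For large $R$, $\theta(f^+_R)$ commutes with $A$ and $\theta(f^-_R)$ commutes with $\theta_w(g)$. Both can be moved onto $\Omega$, so $F_{2R}-F_R=O(R^{-1})$ uniformly in $w\le0$. Thus $F_{2^n}$ converges uniformly. By Lemma \ref{lem:null}(c) its limit is $\langle A\Omega,P_u\theta_w(g)\Omega\rangle$ after smearing in $w<0$, and hence also at $w=0$.

For large $R$ we have $i[\theta(\chi_R),\theta(g)]=-\tilde{\theta}(g')$. It follows that $(\tilde{\theta}-\theta)(g')\Omega=0$, so $(\tilde{\theta}-\theta)(f)\Omega$ is a fixed vector times $\int f$. Its norm is proportional to $R^{-1}$ for $f=\chi_R$, so this vector is $0$. Locality and the Reeh-Schlieder property give $\tilde{\theta}=\theta$. Finally, $c_+\ge0$ because $2\langle\theta(g)\Omega,P_u\theta(g)\Omega\rangle=\frac{c_+}{24\pi}\int(g'')^2$ for real $g$.
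\end{proof*}

Exchanging $u$ and $v$ defines a second constant $c_-$. We now turn to the sharp-time densities
\begin{align}
h(f)&=\int f(x)T_{00}(0,x)\dd x\,,&j(f)&=\int f(x)T_{01}(0,x)\dd x\,.\notag
\end{align}

\begin{proposition}\label{prop:bound}
For $f\in C_0^{\infty}(\R,\R)$ and a constant $a$ with $a+f>0$ we have on $\cD$
\begin{align}
a(H\pm P_1)+h(f)\pm j(f)&\ge-\frac{c_{\pm}}{24\pi}\int\frac{(f')^2}{a+f}\,.\notag
\end{align}
\end{proposition}
\begin{proof*}
We treat the upper sign. For $g\ge0$ we set $\Phi(g)=\frac{c_+}{48\pi}\int(g')^2/g$, with integrand $0$ where $g=0$.

\emph{Step 1: one null line.} Let $\cD_{\theta}$ consist of the polynomials in the $\theta(f)$ applied to $\Omega$, and let $Q$ project onto its closure. As in \cite{Mac1988}, (\ref{eq:vir}) and $P_u\ge0$ determine the vacuum expectation values of $\theta$ recursively. So $\theta$ acts on $\cD_{\theta}$ as the Virasoro field of central charge $c_+$ in its vacuum representation. For that field, Thm.~4.1 of \cite{FHo2005} states that
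\begin{align}
\theta(g)+\Phi(g)&\ge0\qquad(0\le g\in C_0^{\infty}(\R))\,.\label{eq:FH}
\end{align}
By (\ref{eq:vir}), $\theta(\chi_R^2)\to P_u$ on $\cD_{\theta}$. Taking $g=a\chi_R^2+f$ we find there
\begin{align}
aP_u+\theta(f)+\Phi(a+f)&\ge0\,.\label{eq:nullbound}
\end{align}
The space $\cD_{\theta}$ is invariant under $e^{iuP_u}$, so it is a core for all powers of $P_u$ in $Q\cH$. By (\ref{eq:nullbound}) and Lemma \ref{lem:prop}(a), $X=\theta(g)+\Phi(g)$ is essentially self-adjoint on it.

If $A$ is smooth and spacelike to $\supp g\times\{0\}$, the positive operator $QA^*AQ$ commutes weakly with $X$ on $\cD_{\theta}$, and hence it commutes with its closure. Therefore $\langle A\Omega,XA\Omega\rangle=\langle\Omega,QA^*AQX\Omega\rangle\ge0$. By density (\ref{eq:FH}) holds on $\cD_u$, and by Lemma \ref{lem:null}(c) so does (\ref{eq:nullbound}). In particular,
\begin{align}
\pm\theta_v(f)&\le C(\|f\|_{\infty}+\|f'\|_2)(1+P_u)\,.\notag
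\end{align}

For smooth $g$ with $g'\in C_0^{\infty}(\R)$ we now define $\theta_v(g)=\lim_n\theta_v(g\chi_{2^n})$, as a bounded form on the domain of $P_u^{1/2}$. The limit exists because the forms are uniformly bounded and converge on the vectors $A\Omega$ by Lemma \ref{lem:null}(a,c). We have $\theta_v(1)=P_u$ and $i[P_u,\theta_v(g)]=-\theta_v(g')$. Locality and (\ref{eq:vir}) persist when one test function is of this kind and the other has compact support.

\emph{Step 2: adding a null line.} Let $Y$ be a finite sum of a constant and of forms $\theta_w(k)$, with $w\ge v$ and $k=0$ on $[u_0,\infty)$. Let $g>0$ with $g'\in C_0^{\infty}((u_0,\infty))$ and $g(u_0)=a$. We claim that
\begin{align}
Y+aP_u\ge0\quad&\Longrightarrow\quad Y+\theta_v(g)+\Phi(g)\ge0\,.\label{eq:step}
\end{align}
Replacing $g$ by $a+(g-a)\chi_{2^n}$ and letting $n\to\infty$, we may assume that $g-a$ has compact support. For $s\in[0,1]$ put
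\begin{align}
g_s&=a+s(g-a)\,,&\xi_s(u)&=g_s(u)\int_{-\infty}^u\frac{g-a}{g_s^2}\,.\notag
\end{align}
Then $\partial_sg_s=\xi_s'g_s-\xi_sg_s'$, and integration by parts gives $\partial_s\Phi(g_s)=-\frac{c_+}{24\pi}\int\xi_s'''g_s$. Hence $Y_s=\theta_v(g_s)+\Phi(g_s)$ satisfies $\partial_sY_s=i[\theta_v(\xi_s),Y_s]$.

Let $V$ be the propagator of $-\theta_v(\xi_s)$ at $s=1$, given by Lemma \ref{lem:prop} with $G=1+P_u$. Part (c) of that lemma gives $V^*Y_1V=aP_u$. It also shows that $V$ leaves the forms $\theta_w(k\chi_R)$ invariant, because $\supp\xi_s\subset(u_0,\infty)$. So $V^*YV=Y$, and (\ref{eq:step}) follows.

\emph{Step 3: the line $t=0$.} Let $x_0<\dots<x_n$, and let $g>0$ be constant near each $x_i$ and on both sides of $[x_0,x_n]$. Let $k_i$ equal $g-g(x_i)$ on $[x_{i-1},x_i]$ and extend it by constants. Applying (\ref{eq:step}) successively with $v=-x_1,\dots,-x_n$ gives
\begin{align}
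g(x_n)P_u+\sum_{i=1}^n\theta_{-x_i}(k_i)+\Phi(g)&\ge0\,.\label{eq:zigzag}
\end{align}
For a unit vector $\psi\in\cD$, let $q$ be a smooth function with $\dd q=\langle\psi,\mathcal{J}\psi\rangle$. Integration by parts shows that $\lim_l\int_{-\infty}^0(\chi_{2^l})'(u)q(u,v)\dd u$ exists. It is independent of $v$ by Lemma \ref{lem:null}(b), so we can normalize $q$ to make it vanish. Then
\begin{align}
\langle\psi,\theta_{-x_i}(k_i)\psi\rangle&=-\int_{x_{i-1}}^{x_i}g'(u)q(u,-x_i)\dd u\,.\notag
\end{align}
Now refine the partition and let $g\to a+f$ uniformly, with $g'\to f'$ in $L^2$. The expectation value of the sum in (\ref{eq:zigzag}) tends to $-\int f'(x)q(x,-x)\dd x=\frac12\langle\psi,(h(f)+j(f))\psi\rangle$, which proves the result.
\end{proof*}

Let $\|\cdot\|_{(k)}$ denote the norm of the Sobolev space $W^{k,2}(\R)$. We will use the proposition only through the estimates
\begin{align}
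\pm h(f),\ \pm j(f)&\le C\|f\|_{(1)}(1+H)&&(f\text{ real})\,,\label{eq:linear}\\
h(f)\pm j(f)&\ge-C\|f''\|_{\infty}|\supp f|&&(0\le f\in C_0^{\infty}(\R))\,.\label{eq:flatQEI}
\end{align}
For the first, normalize $\|f\|_{(1)}=1$ and take $a=2$. For the second, use $(f')^2\le2f\|f''\|_{\infty}$ and let $a\to0$.

By (\ref{eq:linear}), $h(f)$ and $j(f)$ extend to bounded forms on $\cH_{1/2}$ for all $f\in W^{1,2}(\R)$. Conservation and covariance give
\begin{align}
i[H,h(f)]&=-j(f')\,,&i[P_1,h(f)]&=-h(f')\,.\label{eq:HP}
\end{align}
For real $f\in W^{2,2}(\R)$ the form $h(f)$ is thus admissible in the sense of Appendix \ref{app:prop}, where from now on $G=1+H$. By Lemma \ref{lem:prop}(a),
\begin{align}
\|h(f)(1+H)^{-1}\|&\le C\|f\|_{(1)}^{1/2}\|f\|_{(2)}^{1/2}\,.\label{eq:opbound}
\end{align}
This estimate excludes operator-valued Schwinger terms, as we now show.

\begin{proposition}\label{prop:DS}
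There is a $\kappa\in\R$ such that for all $N,L\in C_0^{\infty}(\R)$, as forms on $\cH_1$,
\begin{align}
i[h(N),h(L)]&=j(N'L-NL')+\kappa\int N'''L\,.\label{eq:DS}
\end{align}
\end{proposition}
\begin{proof*}
Fix $\psi,\psi'\in\cD$ and let $S(N,L)$ be the matrix element of $i[h(N),h(L)]-j(N'L-NL')$. We claim that $S(N,L)=0$ if $N$ is affine near $\supp L$. Apply (A3) and (A4) to time averages of $h(L)$, which converge to $h(L)$ on $\cD$. For $N=1$ the claim is then (\ref{eq:HP}). For $N=x$ it holds because the boost generated by $x\partial_t+t\partial_x$ changes $T_{00}$ at $t=0$ by $x\partial_tT_{00}+2T_{01}=x\partial_xT_{01}+2T_{01}$.

In particular the distribution $S$, which has finite order, is supported on the diagonal. So $S(N,L)=\sum_kS_k(N^{(k)}L)$ with distributions $S_k$, and $S_0=S_1=0$ by the claim. By (\ref{eq:opbound}), $S(e^{i\lambda x}N,e^{-i\lambda x}L)=O(\lambda^3)$ as $\lambda\to\infty$. Therefore $S_k=0$ for $k>3$, and
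\begin{align}
|S_3(NL)|&\le C\|N\|_2\|L\|_2\|(1+H)\psi\|\,\|(1+H)\psi'\|\,.\label{eq:S3}
\end{align}
With $a=NL$ and $b=N'L'$, antisymmetry reads $S_2(a''-2b)+S_3(a'''-3b')=0$. Inserting the same oscillating factors, we find $2S_2(a)+3S_3(a')=0$ for all $a$, and then $S_2(a'')+S_3(a''')=0$. Together these give $S_3(a''')=0$. So $S_3$ is a polynomial, and it is constant because the bound (\ref{eq:S3}) is translation invariant. It follows that $S_2=0$.

As a function of $\psi$ and $\psi'$, this constant is a bounded Hermitean form $\kappa$ on $\cH_1$. It is invariant under spatial translations, so $\kappa\Omega$ is a multiple of $\Omega$. It commutes with the smooth elements of every $\A(O)$, because $N$ and $L$ can be supported anywhere. Hence $\kappa$ is a real number.
\end{proof*}

Taking vacuum expectation values shows that $\kappa=0$ if the theory is invariant under spatial reflection.

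\section{Causal evolution with a lapse function}\label{sec:causal}

Let $N_t(x)$ and $\beta_t$ be smooth real functions for $t\in[0,1]$, with all $N_t$ supported in one compact set. The lapse $N_t$ may change sign. By Lemma \ref{lem:prop} there is a family $V(t)$ of regular unitaries such that
\begin{align}
i\partial_tV(t)&=(h(N_t)+\beta_tP_1)V(t)\,,\qquad V(0)=1\,.\label{eq:evolution}
\end{align}

\begin{lemma}\label{lem:local}
\begin{enumerate}[(a)]
\item A regular $B\in\A(I)'$ commutes with $h(f)$ and $j(f)$ if $f\in W^{1,2}(\R)$ is supported in $\overline{I}$. A regular $B\in\A(I)$ commutes with $P_1-j(\chi)$ if $\chi=1$ near $\overline{I}$.
\item If $\beta=0$ and the intervals $I_k$ cover a compact set containing all $\supp N_t$, then $V(t)\in\bigvee_k\A(I_k)$.
\item Let $g_t$ be a smooth path in the Poincar\'e group with $g_0=1$, and let $(\ell_t(x),\beta_t)$ be the components of the Killing field $g_t^{-1}\dot{g}_t$ on the time-zero line. If $N_t=\chi\ell_t$, then $\Ad V(t)=\Ad U(g_t)^*$ on $\A(I)$, provided that $\chi=1$ on a sufficiently large interval.
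\end{enumerate}
\end{lemma}
\begin{proof*}
(a) By (\ref{eq:linear}) we may assume $f\in C_0^{\infty}(I)$. Averaging $B$ over small Poincar\'e transformations gives smooth operators, to which (A3) and (A4) apply. They and their adjoints converge strongly on $\cH_{1/2}$ to $B$ and $B^*$.

(b) Let $B$ commute with all $\A(I_k)$. By (a) and a partition of unity, sufficiently small averages of $B$ commute with $h(N_t)$. They commute with $V(t)$ by uniqueness of solutions, and so does $B$.

(c) For smooth $A\in\A(I)$, (A4) shows that $A(t)=U(g_t)^*AU(g_t)$ satisfies $\dot{A}=-i[h(N_t)+\beta_tP_1,A]$. So $A(t)V(t)$ and $V(t)A$ solve the same initial value problem.
\end{proof*}

The next proposition says that signals travel no faster than light in the metric $N^2\dd t^2-(\dd x+\beta\dd t)^2$.

\begin{proposition}\label{prop:speed}
Let $I_t=(a(t),b(t))$, where $a<b$ are smooth and
\begin{align}
\dot{a}+\beta_t&\le-|N_t(a)|\,,&\dot{b}+\beta_t&\ge|N_t(b)|\,.\label{eq:outward}
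\end{align}
Then $\Ad V(1)$ maps $\A(I_0)$ into $\A(I_1)$, and this map depends only on $\beta$ and the restrictions $N_t|_{I_t}$.
\end{proposition}
\begin{proof*}
A time-dependent translation reduces us to the case $\beta=0$. We first show that $\Ad V(1)|_{\A(I_0)}$ does not depend on the values $N_t(x)$ for $x>b(t)$. The idea is to follow the right endpoint with a Poincar\'e transformation.

Let $\ell_t$ be the affine function tangent to $N_t$ at $b(t)$, and let $g_t$ be the corresponding path in Lemma \ref{lem:local}(c). Choose an interval $\tilde{I}$ that contains $\overline{I_1}$ and the supports of the lapse functions to be compared. Choose $\chi\in C_0^{\infty}((-R,R))$ with $\chi=1$ near the closure of $\tilde{I}$, and let $V_0$ be the propagator of $-U(g_t)h(\chi\ell_t)U(g_t)^*$. This family is admissible by (\ref{eq:HP}).

By (A4) and uniqueness of solutions, $\Ad V_0(t)=\Ad U(g_t)$ on $\A(\tilde{I})$. So $U(g_t)^*V_0(t)$ is a regular element of $\A(\tilde{I})'$ and commutes with $h(N_t)$. The product $V_0V$ therefore has the generator
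\begin{align}
U(g_t)h(r_t)U(g_t)^*\,,\qquad r_t&=N_t-\chi\ell_t\,.\notag
\end{align}
Write $r_t=r_t^-+r_t^+$, with $r_t^{\pm}$ supported in $\{\pm(x-b(t))\ge0\}$. Because $r_t$ and $r_t'$ vanish at $b(t)$, both parts are continuous functions of $t$ with values in $W^{2,2}(\R)$. Hence $X_{\pm}(t)=U(g_t)h(r_t^{\pm})U(g_t)^*$ are admissible families, with propagators $V_{\pm}$.

The forms $X_-(t)$ and $X_+(t)$ are localized in the double cones $O_-(t)=g_tO_{(-R,b(t))}$ and $O_+(t)=g_tO_{(b(t),R)}$, which touch at the point $q(t)=g_t(0,b(t))$. In the frame carried along by $g_t$, the velocity $\dot{q}$ has components $(N_t(b),\dot{b})$. By (\ref{eq:outward}) it lies in the closed right wedge $\{x\ge|t|\}$. Consequently $O_+(t)$ is spacelike to $O_-(t')$ whenever $t'\le t$.

By Lemma \ref{lem:local}(a), the smooth elements of $\A(O_+(t))$ commute with $X_-(t')$ for $t'\le t$. So $V_-(t)\in\A(O_+(t))'$, and $V_-(t)$ commutes with $X_+(t)$. It follows that $V_-V_+$ has the generator $X_-+X_+$, i.e.\ $V_0V=V_-V_+$. In the same way $V_+(t)$ commutes with $\A(I_0)\subset\A(O_-(0))$. Therefore
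\begin{align}
\Ad V(1)|_{\A(I_0)}&=\Ad(V_0(1)^*V_-(1))|_{\A(I_0)}\,,\notag
\end{align}
and the right-hand side only involves $N_t(x)$ for $x\le b(t)$.

The same argument applies at the left endpoint. Two lapse functions that agree on all $I_t$ can be changed into each other one side at a time, which proves the second claim.

For the first claim, let $\lambda\ge\sup|N_t'|$ and move both endpoints inwards by a small amount $\epsilon e^{-\lambda t}$. The new intervals $I_t^{\epsilon}$ still satisfy (\ref{eq:outward}). To compute $\Ad V(1)$ on $\A(I_0^{\epsilon})$ we may thus cut off $N$ to a compact subset of $I_1$. Then $V(1)\in\A(I_1)$ by Lemma \ref{lem:local}(b), so the image of $\A(I_0^{\epsilon})$ lies in $\A(I_1)$. The algebras $\A(I_0^{\epsilon})$ generate $\A(I_0)$ by additivity.
\end{proof*}

\begin{lemma}\label{lem:additive}
If $I=\bigcup_kI_k$ with open intervals $I_k$, then $\A(I)=\bigvee_k\A(I_k)$.
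\end{lemma}
\begin{proof*}
Let $(t,x)\in O_I$ and let $I'$ be a short interval around $x$, contained in some $I_k$. By Lemma \ref{lem:local}(c) and Proposition \ref{prop:speed}, the time translation of $\A(I')$ by $t$ is implemented by $e^{ith(N)}$ for some $N\in C_0^{\infty}(I)$. By Lemma \ref{lem:local}(b) this unitary lies in $\bigvee_k\A(I_k)$. So this algebra contains the algebra of a double cone around $(t,x)$, and the claim follows from (A1).
\end{proof*}

\section{Transport between spacelike geodesics}\label{sec:transport}

By a \emph{spacetime} we mean a smooth, connected, simply connected, oriented and time-oriented globally hyperbolic Lorentzian surface. A \emph{morphism} is an isometric embedding that preserves both orientations and has a causally convex image. Every spacetime is isomorphic to a causally convex open subset of $\R^2$ with a metric $e^{2\sigma}\dd u\dd v$, see Prop.~4.2 of \cite{FM2016} and Sec.~3 of \cite{BGS2022}. We use such coordinates freely.

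A \emph{frame} $e=(n,m)$ at a point is an orthonormal basis with $n$ pointing to the future and $m$ to the right. It determines a geodesic $\gamma_e$ with $\gamma_e'(0)=m$, along which we extend $n$ and $m$ by parallel transport. A \emph{segment} $\gamma:I\to M$ is a right-pointing spacelike geodesic of unit speed on a bounded open interval, which extends to $\overline{I}$. It lies \emph{in} a set if that set contains $\gamma(\overline{I})$. We let $D(\gamma)$ be the open coordinate rectangle whose left and right corners are the endpoints of $\gamma$.

For a path of frames $e(t)$ we write
\begin{align}
\partial_t\gamma_{e(t)}(x)&=N_t(x)n+\beta_tm\,.\label{eq:jacobi}
\end{align}
Here $\beta_t$ is independent of $x$, because the geodesics have unit speed. Furthermore $\nabla_tm=N_t'n$ and $\nabla_tn=N_t'm$. The Jacobi equation reads $N_t''=KN_t$, where the function $K$ on $M$ is half the scalar curvature, with the appropriate sign convention.

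A \emph{model spacetime} is $\R^2$ with a metric $e^{2\sigma}\dd u\dd v$ such that, for some $R$, $\partial_u\sigma=0$ when $|u|\ge R$ and $\partial_v\sigma=0$ when $|v|\ge R$. It is flat outside the square $[-R,R]^2$. Along a right-pointing spacelike geodesic $u$ increases and $v$ decreases. In both directions the geodesic therefore ends up in one of the half-planes $\pm u>R$ or $\pm v>R$, where it is a straight line in flat coordinates. So it is complete, and $u$ and $v$ take all real values on it. In particular, each bounded set is contained in $D(\gamma)$ for a sufficiently long piece $\gamma$ of it.

For a path of frames in a model spacetime, $N_t$ is affine for large $|x|$, so $|N_t(x)|\le C(1+|x|)$. Any interval $I_0$ is then the start of a family $I_t$ satisfying (\ref{eq:outward}). Let $V$ solve (\ref{eq:evolution}) for $(\chi N_t,\beta_t)$. By Proposition \ref{prop:speed},
\begin{align}
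\tau(A)&:=V(1)AV(1)^*\,,\qquad A\in\A(I_0)\,,\notag
\end{align}
is independent of the cut-off $\chi$, once $\chi=1$ on a large enough interval. This defines an automorphism $\tau$ of $\A_{\mathrm{loc}}=\bigcup_I\A(I)$, which we call the \emph{transport} along the path. It is normal on each $\A(I)$, and it respects composition and reversal of paths.

\begin{proposition}\label{prop:flat}
In a model spacetime the transport depends only on the initial and final frames.
\end{proposition}
\begin{proof*}
The frame bundle is diffeomorphic to $\R^3$. So two paths with the same endpoints are joined by a smooth homotopy $e(s,t)$ with fixed endpoints. Write $\partial_t\gamma=Nn+\beta m$ and $\partial_s\gamma=Ln+\alpha m$. The identity $\nabla_s\partial_t\gamma=\nabla_t\partial_s\gamma$ gives
\begin{align}
\partial_sN-\partial_tL&=\alpha N'-\beta L'\,,&\partial_s\beta-\partial_t\alpha&=N'L-NL'=:W\,.\notag
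\end{align}
Note that $W$ is independent of $x$. Put $X=h(\chi N)+\beta P_1$ and $Y=h(\chi L)+\alpha P_1$. By (\ref{eq:HP}) and (\ref{eq:DS}),
\begin{align}
F&:=\partial_sX-\partial_tY-i[X,Y]=h(\chi'(\beta L-\alpha N))+W(P_1-j(\chi^2))-\kappa\int(\chi N)'''\chi L\,.\notag
\end{align}

Let $V_s(t)$ be the propagator of $X(s,\cdot)$. Since $Y=0$ at $t=0$ and $t=1$, Lemma \ref{lem:prop}(c) shows that $\int_0^1V_s^*(\partial_tY+i[X,Y])V_s\dd t=0$. The Duhamel formula (\ref{eq:duhamel}) and Lemma \ref{lem:prop}(d) then give, as forms on $\cH_{1/2}$,
\begin{align}
\partial_sV_s(1)&=-iV_s(1)\int_0^1V_s(t)^*F(s,t)V_s(t)\dd t\,.\notag
\end{align}
Let $A\in\A(I)$ be smooth. By Proposition \ref{prop:speed}, all $V_s(t)AV_s(t)^*$ are regular elements of one algebra $\A(\tilde{I})$, where $\tilde{I}$ does not depend on the large cut-off $\chi$. If $\chi=1$ near the closure of $\tilde{I}$, they commute with $F$ by Lemma \ref{lem:local}(a). Hence $\partial_s(V_s(1)AV_s(1)^*)=0$. The result extends to all of $\A(I)$ by normality.
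\end{proof*}

Fix a base frame. For a segment $\gamma=\gamma_e|_I$ we let $\pi_{\gamma}:\A(I)\to\A_{\mathrm{loc}}$ be the transport from $e$ to the base frame. A shift of the parameter of $\gamma$ changes $\pi_{\gamma}$ by the corresponding translation. For a bounded open set $O$ we let $\cR(O)$ be the von Neumann algebra generated by the ranges of the $\pi_{\gamma}$ with $\gamma$ in $O$.

If $\gamma_t:I_t\to\R^2$ is a smooth family of segments satisfying (\ref{eq:outward}), then Propositions \ref{prop:speed} and \ref{prop:flat} give
\begin{align}
\pi_{\gamma_0}&=\pi_{\gamma_1}\circ\Ad V(1)\,,\label{eq:dynamics}
\end{align}
where $V$ solves (\ref{eq:evolution}) for any compactly supported extension of $N_t|_{I_t}$. Geometrically, (\ref{eq:outward}) means that the rectangles $D(\gamma_t)$ increase with $t$.

We call an open coordinate rectangle \emph{small} if it is relatively compact in a convex normal neighbourhood. Two spacelike separated points of a small rectangle are joined by a unique segment in it, which depends smoothly on these points. Let $\gamma$ be a segment in a small rectangle and $\tilde{\gamma}$ a segment in $D(\gamma)$. We move the endpoints of $\tilde{\gamma}$ linearly in $(u,v)$ to those of $\gamma$. Then (\ref{eq:dynamics}) yields
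\begin{align}
\pi_{\tilde{\gamma}}&=\pi_{\gamma}\circ\iota\,,\label{eq:small}
\end{align}
with a normal homomorphism $\iota$ that depends only on the metric in the small rectangle.

Long geodesics may have conjugate points. To pass from small to large regions we therefore use the following geometric lemma.

\begin{lemma}\label{lem:sweep}
Suppose that certain segments in a spacetime are called good, subject to two rules:
\begin{enumerate}[(i)]
\item a segment that is covered by good subsegments is good;
\item if $\gamma$ is a good segment in a small rectangle, then all segments in $D(\gamma)$ are good.
\end{enumerate}
Let $\mathcal{G}$ be the open set of points that have a neighbourhood in which all segments are good. If $\Sigma$ is a Cauchy surface and $J(p_0)\cap\Sigma\subset\mathcal{G}$, where $J=J^+\cup J^-$, then $p_0\in\mathcal{G}$.
\end{lemma}
\begin{proof*}
Suppose that $p_0\in J^+(\Sigma)\setminus\mathcal{G}$, the other case being similar. Let $p$ minimize $u+v$ on the compact set $(J^-(p_0)\cap J^+(\Sigma))\setminus\mathcal{G}$. Then $p\in I^+(\Sigma)$, and all points of $J^-(p)\setminus\{p\}$ near $p$ lie in $\mathcal{G}$. Choose a point close to $p$ on each of its two past light rays. The segment between them lies in $J^-(p)\setminus\{p\}$, so a slightly longer segment $\gamma$ lies in $\mathcal{G}$. It is good by (i), and then $p\in D(\gamma)\subset\mathcal{G}$ by (ii). This is a contradiction.
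\end{proof*}

\begin{lemma}\label{lem:model}
The following statements hold in a model spacetime.
\begin{enumerate}[(a)]
\item If $O_1$ and $O_2$ are causally disjoint, then $\cR(O_1)$ and $\cR(O_2)$ commute.
\item For any segment $\gamma_0:I_0\to\R^2$ we have $\cR(D(\gamma_0))=\pi_{\gamma_0}(\A(I_0))$.
\item Let $\mathcal{P}$ be open and causally convex with $\gamma_0(I_0)\subset\mathcal{P}\subset D(\gamma_0)$. For $\gamma$ in $\mathcal{P}$, the map $\pi_{\gamma_0}^{-1}\circ\pi_{\gamma}$ depends only on the metric in $\mathcal{P}$.
\end{enumerate}
\end{lemma}
\begin{proof*}
(a) Let $\gamma_i$ be a segment in $O_i$, say with $\gamma_1$ to the left of $\gamma_2$. Parametrize them by $(a,0)$ and $(0,b)$. Join their frames at $0$ by a path whose base point moves linearly in $(u,v)$. This motion is spacelike and to the right, so the second condition in (\ref{eq:outward}) holds with $b(t)=0$. The transport thus maps $\A((a,0))$ into some $\A((a',0))$, which commutes with $\A((0,b))$.

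(b,c) Note that $\gamma_0(I_0)$ is a Cauchy surface for $\mathcal{P}$. Take two model metrics that agree on $\mathcal{P}$. Call $\gamma$ good if the range of $\pi_{\gamma}$ lies in that of $\pi_{\gamma_0}$ for both metrics, and the two maps $\pi_{\gamma_0}^{-1}\circ\pi_{\gamma}$ coincide. Rule (i) holds by Lemma \ref{lem:additive} and normality, and rule (ii) holds by (\ref{eq:small}). Short subsegments of $\gamma_0$ are good, so $\gamma_0(I_0)\subset\mathcal{G}$. By Lemma \ref{lem:sweep} all segments in $\mathcal{P}$ are good. This proves (c), and taking $\mathcal{P}=D(\gamma_0)$ gives one inclusion in (b). The other follows from additivity.
\end{proof*}

\section{The locally covariant theory}\label{sec:main}

It remains to show that $\cR(O)$ does not depend on the surrounding model spacetime. We write $O\Subset M$ if $O$ is non-empty, open, connected and relatively compact in $M$.

\begin{proposition}\label{prop:independent}
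Let $\psi_1,\psi_2$ be morphisms from a spacetime $M$ into model spacetimes and let $O\Subset M$. Then there is a unique isomorphism of von Neumann algebras $\cR(\psi_1(O))\to\cR(\psi_2(O))$ that takes $\pi_{\psi_1\circ\gamma}$ to $\pi_{\psi_2\circ\gamma}$ for all segments $\gamma$ in $O$.
\end{proposition}
\begin{proof*}
Uniqueness is clear. We identify $M$ with $\psi_1(M)$ and choose a compact set $S=J^+(S)\cap J^-(S)\subset M$ with $\overline{O}$ in its interior. The map $\psi_2$ preserves both families of light rays, so $\psi_2(u,v)=(a(u),b(v))$ with $a',b'>0$. Without changing $\psi_2$ near $S$, we can replace $a$ and $b$ by diffeomorphisms of $\R$ that are translations near $\pm\infty$. The pull-back of the second metric is again a model metric. We may therefore assume that $\psi_2$ is the identity near $S$ and that $\sigma_1=\sigma_2$ on a bounded open neighbourhood $\mathcal{U}$ of $S$. Choose $R$ as in the definition of both model spacetimes, with $\mathcal{U}\subset(-R,R)^2$.

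The closed sets $J^-(S)\setminus\mathcal{U}$ and $J^+(S)\setminus\mathcal{U}$ are disjoint. Let $\vartheta_0$ be a smooth function equal to $0$ on the first and to $1$ on the second. Let $k:\R\to\R$ be smooth, non-decreasing, the identity on $[-R,R]$ and constant near $\pm\infty$. The map $k\times k$ preserves both sets. With $\vartheta=\vartheta_0\circ(k\times k)$, the function
\begin{align}
\sigma_3&=(1-\vartheta)\sigma_1+\vartheta\sigma_2\notag
\end{align}
thus defines a model spacetime, and it equals $\sigma_1$ on $J^-(S)$ and $\sigma_2$ on $J^+(S)$.

We first compare $\sigma_1$ and $\sigma_3$. In the region $\min(u,v)<-R$, $\sigma_1$ is the sum of a function of $u$ and a function of $v$. The metric there is $\dd\hat{u}\dd\hat{v}$, with diffeomorphisms $\hat{u}(u)$ and $\hat{v}(v)$ of $\R$. Let $u_+$ and $v_+$ be the maxima of $u$ and $v$ on $S$. For large $s$ the set
\begin{align}
\{\hat{u}+\hat{v}=-s,\ u<u_+,\ v<v_+\}\notag
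\end{align}
lies in this region and in $I^-(S)$. It is the image of a segment $\gamma_0$ for both metrics, and $O\subset D(\gamma_0)$. Lemma \ref{lem:model}(c) with $\mathcal{P}=I^-(S)\cap D(\gamma_0)$ shows that the maps $\pi_{\gamma_0}^{-1}\circ\pi_{\gamma}$, with $\gamma$ in $O$, agree for $\sigma_1$ and $\sigma_3$. Composing $\pi_{\gamma_0}^{-1}$ for $\sigma_1$ with $\pi_{\gamma_0}$ for $\sigma_3$ gives the required isomorphism for these two metrics. The time-reversed argument compares $\sigma_3$ and $\sigma_2$.
\end{proof*}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Assume (A1)--(A4). There is a functor $\fA$ from the category of spacetimes to the category of unital $C^*$-algebras and injective unital $^*$-homomorphisms, with the following properties.
\begin{enumerate}[(i)]
\item (Causality.) If $\psi_i:M_i\to M$, $i=1,2$, have causally disjoint images, then the ranges of $\fA(\psi_1)$ and $\fA(\psi_2)$ commute.
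\item (Time-slice axiom.) If the image of $\psi:M\to M'$ contains a Cauchy surface of $M'$, then $\fA(\psi)$ is an isomorphism.
\item (Minkowski space.) $\fA(M_0)$ is the norm closure of $\A_{\mathrm{loc}}$, and $\fA(g)=\Ad U(g)$ for Poincar\'e transformations $g$. For each double cone $O$ the image of $\fA(O)$ is a weakly dense subalgebra of $\A(O)$.
\item (Dynamics.) Each segment $\gamma:I\to M$ determines an embedding $\pi_{\gamma}:\A(I)\to\fA(M)$, and $\fA(\psi)\circ\pi_{\gamma}=\pi_{\psi\circ\gamma}$. Equation (\ref{eq:dynamics}) holds for every smooth family of segments that satisfies (\ref{eq:outward}).
\end{enumerate}
\end{theorem}
\begin{proof*}
For $O\Subset M$ choose a causally convex $\tilde{M}$ with $O\Subset\tilde{M}\Subset M$. Multiplying $\sigma$ by a cut-off function gives a morphism from $\tilde{M}$ into a model spacetime. This defines a von Neumann algebra $\cR(O)$ with generating embeddings $\pi_{\gamma}$. Two choices give canonically isomorphic results: apply Proposition \ref{prop:independent} to the component of $\tilde{M}_1\cap\tilde{M}_2$ that contains $\overline{O}$.

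An inclusion $O\subset O'\Subset M$ induces a normal unital embedding $\cR(O)\subset\cR(O')$, and these embeddings are compatible. We define $\fA(M)$ as their $C^*$-inductive limit. A morphism $\psi$ induces isomorphisms $\cR(O)\to\cR(\psi(O))$ that take $\pi_{\gamma}$ to $\pi_{\psi\circ\gamma}$. They define an injective homomorphism $\fA(\psi)$, and $\fA$ is a functor by their uniqueness.

Properties (i) and (iv) can be checked in relatively compact regions, where they follow from Lemma \ref{lem:model}(a) and (\ref{eq:dynamics}). In $M_0$, Lemma \ref{lem:local}(c) shows that $\pi_{\gamma}=\Ad U(g)$ for $\gamma(x)=g(0,x)$. Together with additivity this gives (iii).

For (ii), let $\Sigma\subset\psi(M)$ be a Cauchy surface of $M'$ and let $O'\Subset M'$. Choose $O\Subset\psi(M)$ containing the compact set $J(\overline{O'})\cap\Sigma$. Call a segment in $M'$ good if the range of $\pi_{\gamma}$ lies in $\cR(O)$. The rules of Lemma \ref{lem:sweep} hold by Lemma \ref{lem:additive} and (\ref{eq:small}), and $O\subset\mathcal{G}$. Hence $O'\subset\mathcal{G}$, i.e.\ $\cR(O')\subset\cR(O)$. So $\fA(\psi)$ has dense range, and it is therefore surjective.
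\end{proof*}

\begin{remark}
For the free scalar field, $h(N)$ generates the equations $\dot{\phi}=N\pi$ and $\dot{\pi}=(N\phi')'-Nm^2\phi$. This is the minimally coupled Klein-Gordon equation for the metric $N^2\dd t^2-\dd x^2$. Theorem \ref{thm:main} can thus be read as a definition of minimal coupling that needs no field equation.
\end{remark}

\section{Stress tensor bounds in curved spacetimes}\label{sec:bounds}

Let $O\Subset M$. In a model spacetime we have $\cR(O)\subset\pi_{\gamma}(\A(I))$ for a long segment $\gamma$. We say that a state on $\cR(O)$ has \emph{finite energy} if it equals $\tr(\rho\,\pi_{\gamma}^{-1}(\cdot))$ for a density matrix $\rho$ with $\tr\rho H<\infty$. This does not depend on $\gamma$, because transports are locally implemented by regular unitaries. By the proof of Proposition \ref{prop:independent} it does not depend on the model spacetime either.

A state on $\fA(M)$ has \emph{locally finite energy} if its restrictions to all $\cR(O)$ have finite energy. The proof of the time-slice axiom shows that the isomorphisms in Theorem \ref{thm:main}(ii) preserve this property in both directions. Every spacetime is linked to $M_0$ by a chain of morphisms whose images contain Cauchy surfaces (Prop.~2.4 of \cite{FV2012}), so such states exist on every $M$.

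We will use the following observation. Let $Y$ be a bounded Hermitean form on $\cH_{1/2}$ that commutes with the regular elements of $\A(I_0)'$, where $\overline{I_0}\subset I$. Then $\tr\rho Y$ depends only on the restriction of the finite energy state $\rho$ to $\A(I)$. Indeed, a short smooth time average $\bar{Y}$ of $Y$ is admissible, and $e^{is\bar{Y}}\in\A(I)$ as in Lemma \ref{lem:local}(b). The number $\tr\rho\bar{Y}=-i\partial_s\tr\rho e^{is\bar{Y}}|_{s=0}$ is thus determined by the restriction, and it tends to $\tr\rho Y$ as the averaging is removed.

For a state $\omega$ of locally finite energy, a segment $\gamma=\gamma_e|_I$ and $f\in C_0^{\infty}(I)$ we may therefore define
\begin{align}
\varepsilon(f;e)&=\tr\rho\,h(f)\,,&\mu(f;e)&=\tr\rho\,j(f)\,,\notag
\end{align}
where $\rho$ is any finite energy density matrix that represents $\omega\circ\pi_{\gamma}$. These quantities are continuous in $e$ by Lemma \ref{lem:prop}. As local coordinates on the frame bundle we use $x$ and two parameters $y$ that label the geodesics. Then $\varepsilon$ and $\mu$ are continuous functions of $y$ with values in the distributions in $x$. They thus define distributions on the frame bundle, which depend locally and covariantly on $\omega$.

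\begin{theorem}\label{thm:QEI}
For every state $\omega$ of locally finite energy on $\fA(M)$ there is a unique symmetric tensor distribution $\omega(T_{\mu\nu})$ on $M$ with $\omega(T_{\mu\nu})n^{\mu}n^{\nu}=\varepsilon$. In every frame it satisfies
\begin{align}
n^{\nu}\nabla^{\mu}\omega(T_{\mu\nu})&=\tfrac{\kappa}{2}m^{\nu}\nabla_{\nu}K\,,&m^{\nu}\nabla^{\mu}\omega(T_{\mu\nu})&=\tfrac{\kappa}{2}n^{\nu}\nabla_{\nu}K\,,\label{eq:anomaly}
\end{align}
so it is conserved if $\kappa=0$. If $0\le F\in C_0^{\infty}(M)$ and $t,\xi$ are smooth future-pointing timelike vector fields near $\supp F$, then there is a $c>0$ such that for all such $\omega$
\begin{align}
\omega(T_{\mu\nu}(t^{\mu}\xi^{\nu}F))&\ge-c\,.\label{eq:QEI}
\end{align}
\end{theorem}

The right-hand side of (\ref{eq:anomaly}) has the familiar form of the gravitational anomaly of a chiral theory.

\begin{proof*}
The statements are local. We may assume that $M$ is a model spacetime and that $\omega$ is given by one finite energy density matrix at the base frame. On the frame bundle, let $D_0$ and $D_1$ be the horizontal lifts of $n$ and $m$, and let $Z$ generate the boosts of the frame. Then $[Z,D_0]=D_1$, $[Z,D_1]=D_0$ and $ZK=0$.

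Along a path of frames, Lemma \ref{lem:prop}(c), (\ref{eq:HP}) and (\ref{eq:DS}) give
\begin{align}
\partial_t\varepsilon(f;e(t))&=\mu(N'f-Nf';e(t))-\beta\varepsilon(f';e(t))+\kappa\int N'''f\,.\label{eq:balance}
\end{align}
By (\ref{eq:jacobi}) we have $\partial_t=ND_0+\beta D_1+N'Z$ and $\partial_x=D_1$. Since $N'''=ND_1K+N'K$, equation (\ref{eq:balance}) says that
\begin{align}
N(D_0\varepsilon-D_1\mu-\kappa D_1K)+N'(Z\varepsilon-2\mu-\kappa K)&=0\,.\notag
\end{align}
The two coordinate directions $y$ give Jacobi fields with non-zero Wronskian, so both brackets vanish. With $\hat{\mu}=\mu+\frac{\kappa}{2}K$ we obtain
\begin{align}
Z\varepsilon&=2\hat{\mu}\,,&D_0\varepsilon-D_1\hat{\mu}&=\tfrac{\kappa}{2}D_1K\,.\label{eq:cons0}
\end{align}
Define the pressure by $\varpi=Z\hat{\mu}-\varepsilon$. Applying $Z$ to the second equation once and then again, we find
\begin{align}
D_0\hat{\mu}-D_1\varpi&=\tfrac{\kappa}{2}D_0K\,,&D_1(Z\varpi-2\hat{\mu})&=0\,.\label{eq:cons1}
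\end{align}

In $M_0$ we have $Z\varpi=2\hat{\mu}$, because $T_{\mu\nu}$ is a tensor. This is immediate for vectors in $\cD$, and it extends to finite energy states by (\ref{eq:linear}). By local covariance it holds over the flat region outside the square $[-R,R]^2$. By (\ref{eq:cons1}), $Z\varpi-2\hat{\mu}$ is invariant under the spacelike geodesic flow, and every spacelike geodesic leaves the square. So $Z\varpi=2\hat{\mu}$ everywhere.

The three equations $Z\varepsilon=2\hat{\mu}$, $Z\hat{\mu}=\varepsilon+\varpi$ and $Z\varpi=2\hat{\mu}$ say precisely that $\varepsilon,\hat{\mu},\varpi$ are the $nn$, $nm$ and $mm$ components of a symmetric tensor distribution on $M$. Equation (\ref{eq:anomaly}) is contained in (\ref{eq:cons0}) and (\ref{eq:cons1}).

For (\ref{eq:QEI}), first consider a region foliated by geodesics, with metric $N^2\dd t^2-\dd x^2$ and $N>0$. For $F\ge0$ supported there, continuity in $y$ gives
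\begin{align}
\omega(T_{\mu\nu}(n^{\mu}(n^{\nu}\pm m^{\nu})F))&=\int(\varepsilon\pm\mu)((NF)(t,\cdot);e(t))\dd t\pm\frac{\kappa}{2}\int KF\,\dd\mathrm{vol}\,.\notag
\end{align}
By (\ref{eq:flatQEI}) this is bounded below independently of $\omega$. Near any point we can choose two such foliations, with normals $n_1$ and $n_2$, such that the vector field $t$ is a positive linear combination of $n_1$ and $n_2$. For each $i$, $\xi$ is a positive combination of the null vectors $n_i\pm m_i$. A partition of unity completes the proof.
\end{proof*}

Finally we consider pointlike fields. By an \emph{$H$-bounded scalar field} we mean a boost invariant, bounded Hermitean form $\phi$ on $\cH_{1/2}$ that commutes with the regular elements of $\A(O)'$ for all double cones $O\ni0$. For a segment $\gamma$ with $\gamma(0)=p$ we set $\omega(\phi(p))=\tr\rho\phi$, where $\rho$ has finite energy and represents $\omega\circ\pi_{\gamma}$.

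\begin{theorem}\label{thm:pointwise}
The value $\omega(\phi(p))$ is independent of $\gamma$ and continuous in $p$, so $\phi$ extends to a locally covariant scalar field. Consider the following statement: for every $p\in M$, every smooth timelike vector field $t$ and every real $F\in C_0^{\infty}(M)$ with $F=1$ near $p$, there are $c,C>0$ such that
\begin{align}
|\omega(\phi(p))|&\le C(\omega(T_{\mu\nu}(t^{\mu}t^{\nu}F^2))+c)\label{eq:pointwise}
\end{align}
for all states of locally finite energy. If this holds in $M_0$, then it holds in every spacetime $M$.
\end{theorem}
\begin{proof*}
We work in a model spacetime. Boosting the frame at $p$ with total rapidity $\lambda$ gives a path with $\beta=0$, $N_t(0)=0$ and $N_t'(0)=\lambda$. The Jacobi equation then implies $N_t(x)-\lambda x=O(x^3)$. If $\zeta$ is a test function equal to $1$ near $0$, it follows that
\begin{align}
N_t^{(k)}(x)&=\chi(x)N_t(x)-\zeta(kx)(N_t(x)-\lambda x)\notag
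\end{align}
converges to $\chi N_t$ in $W^{2,2}(\R)$ as $k\to\infty$, uniformly in $t$. Let $V_k$ and $V$ be the corresponding propagators at $t=1$. Near $0$ we have $N_t^{(k)}=\lambda x$. By Proposition \ref{prop:speed} and Lemma \ref{lem:local}(c), $\Ad V_k^*$ acts as a boost on $\A((-\delta,\delta))$ for some $\delta>0$. Hence $\tr(V_k\rho V_k^*\phi)=\tr\rho\phi$. By Lemma \ref{lem:prop}(d) the same holds for $V$, which proves independence of $\gamma$. Continuity also follows from Lemma \ref{lem:prop}.

For the bound we need a local energy estimate. Choose coordinates around $p=(0,0)$ in which the metric is $N^2\dd t^2-\dd x^2$ with $N(p)=1$. Choose $\delta,\nu>0$ such that $0<N\le2$, $|N'|\le\nu$ and $F=1$ for $|t|\le\delta$, $|x|\le4\delta$. Let $k$ be smooth and non-decreasing, with $k=0$ on $(-\infty,-\delta]$ and $k=1$ on $[-\delta/2,\infty)$, and put
\begin{align}
w_t(x)&=e^{\nu t}k(2t+x)k(2t-x)\,.\notag
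\end{align}
Then $\partial_tw\ge\nu w+2|w'|\ge|N'w-Nw'|$. By (\ref{eq:balance}) and (\ref{eq:flatQEI}), the derivatives of $t\mapsto\varepsilon(w_t;e(\pm t))$ are bounded below, independently of $\omega$. For $0\le t\le\delta$ we therefore have
\begin{align}
\varepsilon(w_{-t};e(\pm t))-c\ \le\ \varepsilon(w_0;e(0))&\le\varepsilon(w_t;e(t))+c\,.\label{eq:energy}
\end{align}

We first use the left inequality in $M_0$, with the same $w$. Choose $F_0=1$ near $0$ with support so small that $F_0^2\le Cw_{-|t|}(x)$. Integrating over $t$ and using (\ref{eq:flatQEI}) gives $T_{00}(F_0^2)\le C(h(w_0)+c)$. The assumed bound in $M_0$ then yields $\pm\phi\le C(h(w_0)+c)$, with new constants. In $M$ this says that
\begin{align}
|\omega(\phi(p))|&\le C(\varepsilon(w_0;e(0))+c)\,.\notag
\end{align}
Averaging the right inequality in (\ref{eq:energy}) over $t\in(0,\delta)$ bounds $\varepsilon(w_0;e(0))$ by $\omega(T_{\mu\nu}(n^{\mu}n^{\nu}F_1))+c$, for a test function $F_1\ge0$ supported where $F=1$. We may assume that the vector field $t$ is future-pointing. For large $a$, the fields $at\pm n$ are future-pointing and timelike near $\supp F_1$, and for large $b$ we have $bF^2\ge a^2F_1$. Since
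\begin{align}
bF^2t^{\mu}t^{\nu}-F_1n^{\mu}n^{\nu}&=(bF^2-a^2F_1)t^{\mu}t^{\nu}+F_1(at+n)^{(\mu}(at-n)^{\nu)}\,,\notag
\end{align}
two applications of (\ref{eq:QEI}) give (\ref{eq:pointwise}).
\end{proof*}

\section{Discussion}\label{sec:discussion}

Theorem \ref{thm:main} shows that in $1+1$ dimensions local covariance need not be postulated. It follows from the flat space axioms and the presence of a stress tensor of canonical dimension. Theorems \ref{thm:QEI} and \ref{thm:pointwise} show that the stress tensor then controls the curved theory in the way proposed in \cite{San2024}, whether or not the theory is free. We close with the limitations of these results.

Firstly, we have treated simply connected spacetimes, i.e.\ those with non-compact Cauchy surfaces. On a cylinder our functor gives a net of algebras for all simply connected, causally convex open subsets. We have not constructed a global algebra in which they all embed. For this one would first need a representation of the flat theory on a circle.

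Secondly, we have not verified (A2)--(A4) for the interacting models of constructive field theory, although we expect them to hold there. For that purpose it may help that the exponent in (\ref{eq:canonical}) is only used to derive (\ref{eq:linear}) and (\ref{eq:flatQEI}). Theorem \ref{thm:main} remains true if (\ref{eq:canonical}) is replaced by any polynomial bound together with (\ref{eq:linear}).

Thirdly, the extension need not be unique, since a theory may admit additional couplings to the curvature. Also, Theorem \ref{thm:pointwise} only covers fields that are bounded by the first power of $H$. Our transports are only known to preserve $\cH_{1/2}$, so fields of higher dimension and operator product expansions will require further estimates.

Finally, the method is specific to two dimensions, where all spacelike curves are locally isometric and every spacetime is locally foliated by geodesics. In higher dimensions the evolution between general Cauchy surfaces is not unitarily implemented in the Fock representation, even for free fields \cite{TV1999}. Whether a stress tensor suffices there is a question for future work.

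\appendix

\section{Propagators and commutator bounds}\label{app:prop}

We collect some variants of the commutator theorem of Glimm, Jaffe and Nelson. Let $G\ge1$ be self-adjoint, with scale of spaces $\cK_s$, where $\cK_s$ is the domain of $G^s$ for $s\ge0$. We identify bounded forms on $\cK_{1/2}$ with bounded operators $\cK_{1/2}\to\cK_{-1/2}$. A family $X(t)$, $t\in[0,1]$, of such Hermitean forms is \emph{admissible} if $X^{\sharp}(t)=i[G,X(t)]$, initially defined on $\bigcap_s\cK_s$, is also bounded on $\cK_{1/2}$, and both families are strongly continuous in $t$.

\begin{lemma}\label{lem:prop}
Let $X(t)$ be admissible.
\begin{enumerate}[(a)]
\item Each $X=X(t)$ maps $\cK_{3/2}$ into $\cK_{1/2}$. It maps $\cK_1$ into $\cK_0$ with norm at most $\|X\|^{1/2}(\|X\|+\|X^{\sharp}\|)^{1/2}$, and it is essentially self-adjoint on every core for $G$.
\item The equation $i\dot{\psi}=X(t)\psi$ in $\cK_{-1/2}$ has a unique weakly continuous $\cK_{1/2}$-valued solution $V(t)\psi_0$ for each $\psi_0\in\cK_{1/2}$. The propagator $V(t)$ is unitary on $\cK_0$, and $V(t)$ and $V(t)^*$ are bounded and strongly continuous on $\cK_{1/2}$.
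\item Let $Y(t)$ be a $C^1$ family of bounded forms on $\cK_{1/2}$. Suppose that $i[X(t),Y(t)]$, defined on $\bigcap_s\cK_s$, extends to a strongly continuous family of such forms. Then
\begin{align}
V^*YV|_0^t&=\int_0^tV^*(\dot{Y}+i[X,Y])V\dd t'\,.\notag
\end{align}
\item If $X_k$ are admissible, and $X_k\to X$ and $X_k^{\sharp}\to X^{\sharp}$ in norm, uniformly in $t$, then $V_k(t)\to V(t)$ strongly on $\cK_{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof*}
(a) The identity $GX=XG-iX^{\sharp}$ gives the first statement, with norm at most $\|X\|+\|X^{\sharp}\|$. The second follows by interpolation. The third is the commutator theorem, Sec.~X.5 of \cite{RS1975}.

(b,c) Let $\Lambda=(1+\epsilon G)^{-1}$. The solutions for the bounded generator $\Lambda X\Lambda$ satisfy $\partial_t\langle\psi,G\psi\rangle=-\langle\Lambda\psi,X^{\sharp}\Lambda\psi\rangle$. By Gronwall's inequality they are bounded in $\cK_{1/2}$, uniformly in $\epsilon$. A weak limit point as $\epsilon\to0$ solves the equation for $X$.

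For any two solutions $\psi,\psi'$ we differentiate $\langle\Lambda\psi,Y\Lambda\psi'\rangle$ and use
\begin{align}
\Lambda X&=X\Lambda+i\epsilon\Lambda X^{\sharp}\Lambda\,.\notag
\end{align}
The map $\epsilon\Lambda:\cK_{-1/2}\to\cK_{1/2}$ has norm at most $1$ and tends strongly to $0$. So the last term is uniformly bounded on $\cK_{1/2}$ and tends strongly to $0$. Dominated convergence gives the formula in (c) between $\psi$ and $\psi'$. For $Y=1$ it gives uniqueness and, since we can also solve backwards in time, unitarity. For $Y=G$ it shows that the $\cK_{1/2}$-norm of a solution is continuous, which gives strong continuity.

(d) The $V_k(t)$ are uniformly bounded on $\cK_{1/2}$. The Duhamel formula
\begin{align}
V(t)^*V_k(t)-1&=-i\int_0^tV^*(X_k-X)V_k\dd t'\label{eq:duhamel}
\end{align}
shows that $\eta_k(t)=(V_k(t)-V(t))\psi_0$ tends weakly to $0$ in $\cK_{1/2}$. Using this and (c) with $Y=G$ for both propagators, we find for each $t$
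\begin{align}
\langle\eta_k(t),G\eta_k(t)\rangle&=-\int_0^t\langle\eta_k,X^{\sharp}\eta_k\rangle\dd t'+o(1)\,.\notag
\end{align}
The bounded function $z(t)=\limsup_k\langle\eta_k(t),G\eta_k(t)\rangle$ thus satisfies $z(t)\le C\int_0^tz$, so it vanishes.
\end{proof*}

By (b), products of propagators can be differentiated weakly with the Leibniz rule. In particular, $V_1V_2$ is the propagator of $X_1+V_1X_2V_1^*$ whenever this family is admissible.

\end{document}
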